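\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}
\def\bP{\mathbf P}\def\bE{\mathbf E}
\def\eps{\varepsilon}\def\W{\mathcal W}\def\cL{\mathcal L}

\begin{document}
\title[Increasing subsequences]{The limit law of the longest increasing subsequence of a random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest number $L_n$ of order statistics of an $n$-step random walk that are attained in chronological order. For centered increments with a moment of order greater than two, $L_n$ is asymptotic to the maximal height of the walk above its past minimum, multiplied by a deterministic factor. This factor is a constant times $(\log n)^{3/4}$ for increments with a density, and a constant times $(\log n)^{3/2}$ for integer increments. We identify both constants. In particular $L_n/\E L_n$ has a universal limit law, that of the normalized maximum of reflecting Brownian motion.
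\end{abstract}
\maketitle

\textit{Key words:} Branching processes, Brownian embedding, limit theorems, longest increasing subsequence, order statistics, random walk, stochastic control.

\smallskip
\textit{AMS 2010 Mathematics Subject Classification:} 60G50, 60F05, 60J80, 60K35.

\section{Introduction}

Let $S_0=0$ and $S_k=X_1+\cdots+X_k$ be a random walk whose increments are independent copies of a variable $X$, with $\E X=0$ and $\E X^2=\sigma^2\in(0,\infty)$. Fluctuation theory says a great deal about the order statistics of $(S_0,\ldots,S_n)$. Their individual laws are given by the Pollaczek--Wendel identity \cite{Wendel}. Schehr and Majumdar \cite{SM} looked for universal laws in their spacings, and Pitman and Tang \cite{PT} obtained their joint limit near the minimum from the Feller chains. Much less is known about the order in which these values are attained. A basic statistic of that order is the length of the longest increasing subsequence,
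\[
L_n:=\max\{\ell:\ S_{k_1}\le\cdots\le S_{k_\ell}\ \text{for some } 0\le k_1<\cdots<k_\ell\le n\}.
\]
For an i.i.d.\ continuous sample this is Ulam's problem, and the length is asymptotic to $2\sqrt n$ \cite{Ham,LS,VK}.

For a random walk, the ladder points form an increasing subsequence with length of order $\sqrt n$. Angel, Balka and Peres \cite{ABP} proved that $\E L_n\le\sqrt n\exp(C\sqrt{\log n\log\log n})$, and that $\E L_n\ge c\sqrt n\log n$ for the simple symmetric walk. They asked whether $L_n/\sqrt n$ is bounded by a power of $\log n$ \cite[Question 5.1]{ABP}. See \cite{PP} for heavy-tailed increments. On the basis of simulations, Mendon\c ca \cite{Men} conjectured that $\E L_n\sim e^{-1}\sqrt n\log n$ for continuous increments, and that $L_n/\E L_n$ has a universal limit law. Mendon\c ca, Schawe and Hartmann \cite{MSH} observed that this unknown law resembles a Gumbel law.

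We determine the first order behavior of $L_n$. It is governed by the \emph{rise} of the walk,
\[
R_n:=\max_{0\le j\le k\le n}(S_k-S_j),
\]
and by two kinds of constants. The first comes from the following result of Otto, Palmieri and Wagner, which we have renormalized by Brownian scaling.

\begin{theorem}\cite[Theorem 2]{OPW}\label{thm:OPW}
Let $W_1,W_2,\ldots$ be independent two-sided Brownian motions. There is $\beta\in(0,\infty)$ such that
\[
\frac1{M(\log M)^{3/4}}\sup\Big\{\sum_{i=1}^{M-1}W_i(g_i):\ g_0=g_M=0,\ \sum_{i=0}^{M-1}(g_{i+1}-g_i)^2\le M\Big\}\longrightarrow\beta
\]
in $L^1$ as $M\to\infty$, the supremum being over real sequences $g$.
\end{theorem}

In the notation of \cite{OPW}, $\beta=2^{7/4}(\alpha/3)^{3/4}$. We need the convergence only along powers of two. Next, for $\gamma\in\{\frac12,1\}$ let $q=q_\gamma$ be the solution, positive on $(0,\infty)$, of
\begin{equation}\label{eq:ode}
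q'(z)=\gamma-1+\frac{z+q(z)}{q(z)^3},\quad q(0)=0,
\end{equation}
and put
\[
\Lambda_\gamma:=\lim_{Z\to\infty}Z\exp\Big(-\int_0^Z\frac{dz}{z+q(z)}\Big).
\]
Lemma \ref{lem:ode} shows that $q$ is well defined and that $0<\Lambda_\gamma<\infty$.

\begin{theorem}\label{thm:main}
Assume that $\E|X|^{2+\eps_0}<\infty$ for some $\eps_0>0$.
\begin{itemize}
\item[(a)] If $X$ has a density, then
\[
\frac{L_n}{R_n(\log n)^{3/4}}\longrightarrow\frac{2^{1/4}\beta\sqrt{\Lambda_{1/2}}}{\sigma}\quad\text{in probability}.
\]
\item[(b)] If the support of $X$ generates the group $\Z$, then
\[
\frac{L_n}{R_n(\log n)^{3/2}}\longrightarrow\frac{\beta^2\Lambda_1}{2^{3/2}\sigma^2}\quad\text{in probability}.
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:law}
Let $B^*:=\max_{0\le t\le1}|B_t|$ for a standard Brownian motion $B$. In cases (a) and (b) respectively,
\[
\frac{L_n}{\sqrt n(\log n)^{3/4}}\stackrel d\longrightarrow2^{1/4}\beta\sqrt{\Lambda_{1/2}}\,B^*
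\qquad\text{and}\qquad
\frac{L_n}{\sqrt n(\log n)^{3/2}}\stackrel d\longrightarrow\frac{\beta^2\Lambda_1}{2^{3/2}\sigma}B^*,
\]
with convergence of all positive moments. In both cases $L_n/\E L_n\stackrel d\longrightarrow\sqrt{2/\pi}\,B^*$.
\end{corollary}

So the conjectured universality holds, but the limit law is not Gumbel, and $\sqrt n\log n$ is the correct scale in neither case. The coefficient of variation of $B^*$ is $0.408$. The sample mean and variance reported in \cite{MSH} for Gaussian walks with $10^8$ steps give $0.414$.

The theorem also applies to the walk seen from its minimum. Following \cite{PT}, let $S^\uparrow$ be the upward Feller chain, obtained by summing only the increments $X_k$ with $S_k>0$, and let $N_n^+$ be the number of such $k\le n$.

\begin{corollary}\label{cor:feller}
Theorem \ref{thm:main} remains true if $L_n$ and $R_n$ are replaced by the length of the longest increasing subsequence and the maximum of $(S_k^\uparrow,\,0\le k\le N_n^+)$.
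\end{corollary}

The proof also answers the question of \cite{ABP} for every walk with finite variance.

\begin{proposition}\label{prop:general}
If $\E X=0$ and $0<\E X^2<\infty$, then the sequence $L_n/(\sqrt n(\log n)^{3/2})$ is tight.
\end{proposition}

The upper bounds in Theorem \ref{thm:main} need only finite variance. We have not proved this for the lower bounds, and we know no closed form for $\beta$.

Here is the idea of the proof. We start from two tools used in \cite{PT}, Knight's branching description of the simple walk and Brownian embedding. In the branching description, an increasing subsequence is a schedule of immigration into a critical population. The problem is to introduce as many immigrants as possible, knowing all offspring numbers in advance, while keeping the population small. By varying the immigration rate one steers the population through regions of low fertility. Over a bounded range of scales this is the problem of Theorem \ref{thm:OPW}. As the resolution is refined, the local immigration rate $Y$ then evolves in logarithmic time like a controlled diffusion
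\begin{equation}\label{eq:control}
dY=\kappa\sqrt\omega\,dt+\omega\,dB,\qquad Y\ge0,\qquad\kappa:=\sqrt2\,\beta,
\end{equation}
in which the volatility $\omega$ is to be chosen. The reward is $Y$ on a lattice. For a density it is $\sqrt Y$, because of the law $2\sqrt n$. The Bellman equation of this problem reduces to \eqref{eq:ode}.

The exponent $3/4$ goes back to the matching theorem of Leighton and Shor \cite{LSh}, and it also occurs in \cite{DW,GGN}. The method of combining concentration in blocks with a count of coarse curves follows \cite{LSh,DW,OPW}. The problem of \cite{OPW} has recently been connected with the asymptotics of minimax matching \cite{COP,COPW}. Continuous versions of the branching flow below appear in \cite{BLG,AHS}.

\smallskip
{\bf Organization of the paper:} Section \ref{sc2} introduces the branching flow, its Gaussian approximation and the value function of \eqref{eq:control}. Section \ref{sc3} treats simple symmetric walks. Section \ref{sc4} treats general walks and proves the results above.

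Throughout, $\gamma\in\{\frac12,1\}$, and w.h.p.\ means with probability tending to one. The constants $c,C$ are absolute in Sections \ref{sc2} and \ref{sc3}, apart from dependence shown by subscripts. In Section \ref{sc4} they may depend on the law of $X$.

\section{Branching flows and two variational problems}\label{sc2}

\subsection{The flow}
Let $(\xi_{x,i},\,x\ge0,\,i\in\Z)$ be i.i.d.\ with $\P(\xi=j)=2^{-j-1}$ for $j\ge0$, so the mean is $1$ and the variance is $2$. Define nondecreasing maps $\Theta_x:\Z\to\Z$ by $\Theta_x(0)=0$ and $\Theta_x(i)-\Theta_x(i-1)=\xi_{x,i}$. Let $\mathcal G_x:=\sigma(\Theta_y,\,y<x)$. A \emph{trajectory} with \emph{immigration} $(a_x)$ is an integer sequence satisfying
\[
\ell_{x+1}=\Theta_x(\ell_x)+a_x .
\]
It is a \emph{line of slope} $s$ if $a_x\equiv s$. It is \emph{admissible} if $\ell_0=0$ and all $a_x\ge0$. Trajectories are monotone in their initial value and in their immigration.

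If $(p_x,\,x\ge u)$ is a trajectory adapted to $(\mathcal G_x)$, the maps $i\mapsto\Theta_x(p_x+i)-\Theta_x(p_x)$, $x\ge u$, are independent copies of $\Theta_0$, independent of $\mathcal G_u$. We call them the flow \emph{recentered} along $p$. For any trajectory $\ell$, the difference $\ell-p$ is a trajectory of the recentered flow.

For a simple symmetric walk, a \emph{descent at level} $x$ is a step from $x+1$ to $x$. A \emph{staircase} is a chronological sequence of descents with nondecreasing levels. Given $a_0,\ldots,a_{H-1}\ge0$, the \emph{greedy} staircase takes the first $a_0$ descents at level $0$, then the next $a_1$ descents at level $1$, and so on. It ends no later than any other staircase with the same counts.

\begin{lemma}\label{lem:code}
The flow can be constructed from a simple symmetric walk started at $0$ so that the following holds. If $\ell$ is admissible with immigration $(a_x)$, then $\ell_{x+1}$ is the number of descents at level $x$ made by the time the greedy staircase has dealt with level $x$. In particular, this staircase ends before the walk hits $H$ if and only if $\ell_H=0$.
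\end{lemma}

\begin{proof}
For $x,i\ge1$ let $\xi_{x,i}$ be the number of descents at level $x$ between the $(i-1)$th and $i$th descents at level $x-1$. These variables are independent with the required law \cite{Knight}. Choose the others independently. When level $x-1$ has been dealt with, the walk is at or below $x-1$ and has made $\ell_x$ descents at that level. So it has made $\Theta_x(\ell_x)$ descents at level $x$. Conclude by induction.
\end{proof}

\begin{lemma}\label{lem:noise}
Let $\Delta$ be a trajectory on $[0,h]$ with deterministic initial value and immigration, and suppose $|\Delta_0|+\sum_x|a_x|\le wh$. Put $m_x:=\Delta_x-\Delta_0-\sum_{y<x}a_y$. Then
\[
\P\Big(\max_{x\le h}|m_x|>th\Big)\le2\exp\Big(-\frac{t^2}{12(w+t)}\Big),\qquad t>0.
\]
\end{lemma}

\begin{proof}
Given $\mathcal G_x$, the increment $m_{x+1}-m_x$ is, up to sign, a sum of $|\Delta_x|$ independent copies of $\xi-1$. Also $\E e^{\theta(\xi-1)}\le e^{3\theta^2}$ for $|\theta|\le\frac14$. Until $|m|$ exceeds $th$ we have $|\Delta_x|\le(w+t)h$. Optional stopping gives the bound $2\exp(-\theta th+3\theta^2(w+t)h^2)$. Take $\theta=t/(6(w+t)h)$.
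\end{proof}

\subsection{Gaussian approximation in a block}
Fix $M\ge3$ and put $\lambda:=\log M$. A \emph{profile} is an integer sequence $g=(g_0,\ldots,g_M)$, interpolated linearly to a function $g(x)$ on $[0,M]$. Let
\[
\|g\|_p:=\Big(\frac1M\sum_{i<M}|g_{i+1}-g_i|^p\Big)^{1/p}.
\]
For $r\ge1$ we have
\begin{equation}\label{eq:count}
\#\{g:\ |g_0|\le101M,\ \|g\|_1\le r\}\le(Cr)^M .
\end{equation}
Let $W$ be a planar white noise. For $k\in\{1,2,\ldots,\infty\}$ define the signed integral
\[
\W_k(g):=\frac1M\int_0^M\!\!\int_0^{g(\lfloor kx\rfloor/k)}W(dx,dy),
\]
with upper limit $g(x)$ if $k=\infty$. Thus $\W_1(g)=M^{-1}\sum_{i<M}W_i(g_i)$, with $W_i$ as in Theorem \ref{thm:OPW}.

\begin{lemma}\label{lem:gauss}
The following hold uniformly in $k$.
\begin{itemize}
\item[(i)] For $\eps>0$ there are arbitrarily large $M$ such that for all $r\ge1$, the expected maximum of $\W_k(g)$ over profiles with $|g_0|,|g_M|\le101M$ and $\|g\|_2\le r$ is at most
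\[
(1+\eps)\beta\lambda^{3/4}\sqrt r+C_\eps\lambda^{3/4}+Cr^{3/4}.
\]
\item[(ii)] Fix $\rho\ge2$ and let $\mathcal P_\rho$ be the set of profiles with $g_0=g_M=0$ and $\|g\|_2\le\rho$. As $M\to\infty$ along powers of two, $\max_{\mathcal P_\rho}\W_k\ge(\beta\sqrt{\rho-1}-o_\P(1))\lambda^{3/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
The variance of $\W_k(g)-\W_1(g)$ is at most $\|g\|_1/M$. So the expected maximum of its modulus over the set in \eqref{eq:count} is at most $C\sqrt{r\log(2r)}$, and we may take $k=1$.

(i) Let $\theta>0$ be small, let $M'$ be a large power of two, and put $M:=M'-2\lceil\theta M'\rceil$. Extend each profile linearly to zero over $\lceil\theta M'\rceil$ sites on either side. The root mean square increment of the extension is at most $r+C/\theta$. The Brownian motions at the added sites are centered and independent of the original maximizer, so including them does not decrease the expected maximum. By Theorem \ref{thm:OPW} and scaling, this is at most $(M'/M)(\beta+o(1))(\log M')^{3/4}\sqrt{r+C/\theta}$.

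(ii) Apply Theorem \ref{thm:OPW} to real sequences with $\|g\|_2\le\rho-1$, and round the maximizer down. The result lies in $\mathcal P_\rho$. Rounding changes $\W_1$ by at most
\[
\max_{g\in\mathcal P_\rho}\frac1M\sum_i\max_{0\le y\le1}|W_i(g_i+y)-W_i(g_i)|.
\]
For fixed $g$ the summands are i.i.d.\ with exponential moments. By \eqref{eq:count}, this maximum has expectation at most $C_\rho$.
\end{proof}

For integers $D,k\ge1$ and $\Gamma\ge0$ put $h:=Mk$. Let $\Delta^g$ be the trajectory on $[0,h]$ with $\Delta^g_0=Dkg_0$ and immigration $D(g_{i+1}-g_i)+\Gamma$ on $[ik,(i+1)k)$. Define its \emph{noise} $\nu(g)$ by
\[
\Delta_h^g=Dkg_M+h(\Gamma+\nu(g)).
\]

\begin{lemma}\label{lem:clt}
Fix $M$. If $D\to\infty$, $\Gamma/D\to0$ and $k\to k_*\in\{1,2,\ldots,\infty\}$, then the finite-dimensional distributions of $\nu/\sqrt{2D}$ converge to those of $\W_{k_*}$.
\end{lemma}

\begin{proof}
The variable $h\nu(g)$ is the sum over $x<h$ of the signed sum of $\xi_{x,i}-1$ over $i$ between $0$ and $\Delta_x^g$. Reveal these variables one at a time, in increasing order of $x$. For finitely many profiles this gives a vector martingale whose increments are i.i.d.\ variables with bounded predictable coefficients. By Lemma \ref{lem:noise}, $\max_x|\Delta_x^g-Dkg(x/k)|=o_\P(Dk)$. So there are $O_\P(Dh^2)$ increments, and the bracket of $h\nu(g)$ and $h\nu(g')$ is $2Dh^2(\E[\W_{k_*}(g)\W_{k_*}(g')]+o_\P(1))$. The martingale central limit theorem applies.
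\end{proof}

By passing to subsequences, Lemmas \ref{lem:gauss} and \ref{lem:clt} give estimates for large $D$ that are uniform in $k$.

\begin{lemma}\label{lem:block}
Let $\eps$ and $M$ be as in Lemma \ref{lem:gauss}(i), and let $\Gamma=0$. There is $r_0\ge\lambda^2$ such that the following holds for all large $D$ and all $k$. Call $g$ \emph{small} if $\|g\|_1\le r_0$. Put $r(g):=1+\|g\|_2$ if $g$ is small, and $r(g):=1+\|g\|_1$ otherwise. There is a $\mathcal G_h$-measurable $\zeta\ge0$ with $\E e^\zeta\le C$, such that every $g$ with $|\Delta^g_0|,|\Delta^g_h|\le100Dh$ satisfies, with $r=r(g)$,
\begin{equation}\label{eq:block}
|\nu(g)|\le\sqrt D\Big[(1+\eps)\kappa\lambda^{3/4}\sqrt r+C_\eps\lambda^{3/4}+Ar^{3/4}+A\sqrt{r\zeta}\Big]+A\zeta .
\end{equation}
Here $A$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\zeta$ be the least nonnegative number with this property. We show $\P(\zeta>t)\le Ce^{-2t}$ for integers $t\ge0$. Only profiles with $|g_0|\le100M$ matter. Apply Lemma \ref{lem:noise} with $w=100Dr$. If $A$ is large, a given $g$ violates \eqref{eq:block} with $\zeta=t$ with probability at most $2\exp(-\sqrt{\|g\|_1}-3t)$. For fixed $M$ this is summable in $g$. Choose $r_0$ so that the sum over profiles that are not small is at most $e^{-3t}$. Choose $t_0$ so that the whole sum is at most $e^{-2t}$ for $t>t_0$.

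There remain finitely many $t$ and finitely many small profiles. As $D\to\infty$, w.h.p.\ all of these profiles have $|\nu(g)|\le D$, so those that matter have $|g_M|\le101M$. By Lemma \ref{lem:clt} it is enough to bound the probability of a violation with $\sqrt2\,\W_k$ in place of $\nu/\sqrt D$. Profiles with $\lfloor r(g)\rfloor=j$ have $\|g\|_2\le j$ and $\operatorname{Var}\W_k(g)\le Cj$. By Lemma \ref{lem:gauss}(i) and Gaussian concentration, they contribute at most $2\exp(-\sqrt j-2t)$ if $A$ is large. Sum over $j$.
\end{proof}

\subsection{The value function}

\begin{lemma}\label{lem:ode}
Equation \eqref{eq:ode} has a unique continuous solution that is positive on $(0,\infty)$. It satisfies $q(z)\sim(3z)^{1/3}$ at $0$ and $q(z)=O(\sqrt z)$ at $\infty$. The function
\[
\phi(z):=z^\gamma\exp\Big(\gamma\int_z^\infty\frac{q(w)\,dw}{w(w+q(w))}\Big)
\]
satisfies $\phi'/\phi=\gamma/(z+q)$, $\phi''=-\phi'/q^3$ and $\phi(0+)=\Lambda_\gamma^\gamma\in(0,\infty)$.
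\end{lemma}

\begin{proof}
The right side of \eqref{eq:ode} decreases in $q$ and is at least $q^{-2}-1$. So solutions with positive initial value are global, they have a common positive lower bound at each $z>0$, and the distance between two solutions does not increase. This gives uniqueness, and existence on letting the initial value tend to $0$. Next,
\[
(q^3)'=3+3z/q-3(1-\gamma)q^2 .
\]
Near $0$ this gives $q^3\ge2z$, and then $(q^3)'\to3$. For $C\ge2$ the function $C\sqrt z$ is a supersolution on $[1,\infty)$. The identities for $\phi$ follow by differentiation. The value at $0$ follows from $\phi(z)\sim z^\gamma$ at $\infty$ and the integrability of $1/(z+q)$ at $0$.
\end{proof}

For a parameter $\bar\kappa>0$ and $t,y>0$ put
\[
\vartheta:=\tfrac14\bar\kappa^2t^{3/2},\qquad z:=y/\vartheta,\qquad\Phi(t,y):=\vartheta^\gamma\phi(z),\qquad\omega_*(t,y):=\tfrac14\bar\kappa^2t\,q(z)^2 .
\]
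The function $\Phi$ is smooth, increasing in both variables and concave in $y$, and $\Phi\ge y^\gamma$. From Lemma \ref{lem:ode},
\begin{equation}\label{eq:Phi}
\Phi_t=\frac{3\gamma}{2t}\,\frac q{z+q}\,\Phi,\qquad\bar\kappa\sqrt{\omega_*}\,\Phi_y=\tfrac43\Phi_t,\qquad\tfrac12\omega_*^2\Phi_{yy}=-\tfrac13\Phi_t .
\end{equation}
Since $4\sqrt x-x^2\le3$, we obtain the Bellman inequality
\begin{equation}\label{eq:bellman}
\bar\kappa\sqrt\omega\,\Phi_y+\tfrac12\omega^2\Phi_{yy}\le\Phi_t\qquad\text{for all }\omega\ge0 .
\end{equation}
For $\bar\kappa=\kappa$ the value $\Phi(1,0+)$ is
\[
c_\gamma:=(\beta^2\Lambda_\gamma/2)^\gamma .
\]

Finally we record a union bound that will be used several times.

\begin{lemma}\label{lem:union}
Given $A,\theta>0$ there is $\eta>0$ with the following property. Consider at most $e^{AQ}$ sequences, each of at most $AQ$ trials. Suppose that every trial fails with conditional probability at most $\eta$, given the earlier trials of its sequence. Then with probability at least $1-e^{-Q}$, no sequence has more than $\theta Q$ failures.
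\end{lemma}

\begin{proof}
The complementary event has probability at most $e^{AQ}2^{AQ}\eta^{\theta Q}$.
\end{proof}

\section{Increasing subsequences of simple symmetric walks}\label{sc3}

Let $V_\gamma(n)$ be the maximum of $\sum_xa_x^\gamma$ over staircases in the first $n$ steps of a simple symmetric walk, where $a_x$ is the number of descents of the staircase at level $x$.

\begin{theorem}\label{thm:srw}
As $n\to\infty$, $V_\gamma(n)=c_\gamma(\frac12\log n)^{3\gamma/2}(R_n+o_\P(\sqrt n))$.
\end{theorem}

This is a consequence of the following statement about the flow.

\begin{proposition}\label{prop:flow}
For every $\eps>0$, the following hold w.h.p.\ as $H\to\infty$.
\begin{itemize}
\item[(i)] Every admissible trajectory on $[0,H]$ with $\max_x\ell_x\le H\sqrt{\log H}$ has $\sum_xa_x^\gamma\le(c_\gamma+\eps)H(\log H)^{3\gamma/2}$.
\item[(ii)] Some admissible trajectory with $\ell_H=0$ has $\sum_xa_x^\gamma\ge(c_\gamma-\eps)H(\log H)^{3\gamma/2}$.
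\end{itemize}
\end{proposition}

In both parts we use consecutive intervals of length $M^K$, called \emph{blocks} of generation $0$. Each block of generation $j<K$ is cut into $M$ equal \emph{children}, of generation $j+1$. We put $N:=K\lambda$, and $K$ will be chosen so that $N\sim\log H$.

\subsection{Proof of Proposition \ref{prop:flow}(i)}
Fix $\eps\in(0,1)$ and a large $M$ as in Lemma \ref{lem:block}. Let $D:=\lceil N\rceil$. Continue all trajectories with zero immigration. At the cost of a factor $1+1/M$, we may then assume that $H=mM^K$ with $M\le m\le M^2$. By monotonicity and Lemma \ref{lem:noise}, w.h.p.\ the continued trajectories stay below $2H\sqrt{\log H}$.

By Lemma \ref{lem:noise}, recentering and a union bound, the following also hold w.h.p.
\begin{itemize}
\item[(E1)] On every block $I$, for all integers $p,s\in[0,H^2]$, the lines with initial value $p$ and slopes $s$ and $s+D$ end at most $100D|I|$ apart.
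\item[(E2)] On every block of generation $0$, the line of slope $D$ with initial value $0$ ends above $2H\sqrt{\log H}$.
\end{itemize}

\emph{Step 1: approximation by lines.} Let $\ell$ be one of our trajectories. We attach a line $p_I$ to every block $I=[u,v]$, and write $e_I:=\ell-p_I$. Once an initial value $p_I(u)\in[0,\ell_u]$ is given, the slope $s_I$ is the largest multiple of $D$ for which $p_I(v)\le\ell_v$. Thus $0\le s_I\le H^2$. In generation $0$ take $p_I(u)=\ell_u$. If $I$ has children $J_0,\ldots,J_{M-1}$ of length $k$, start $p_{J_0}$ at $p_I(u)+Dkg_0$, where $g_0:=\lfloor e_I(u)/(Dk)\rfloor$. Start each later child where the preceding one ends. By (E1) and induction,
\[
0\le e_I(u),\,e_I(v)\le100D|I|\quad\text{for every block}.
\]
Define the profile $g=g^I$ by $g_{i+1}:=g_i+(s_{J_i}-s_I)/D$. The concatenation of the children's lines, minus $p_I$, is the trajectory $\Delta^g$ of the flow recentered along $p_I$. Let $\nu_I$ be its noise, and let $\zeta_I$ be the variable of Lemma \ref{lem:block} for this flow. Then \eqref{eq:block} applies to $\nu_I$. Put
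\[
y_I:=s_I+\frac{e_I(v)-e_I(u)}{|I|}.
\]
The errors of the children telescope, so
\begin{equation}\label{eq:y}
|y_I-s_I|\le100D,\qquad\frac1M\sum_iy_{J_i}-y_I=-\nu_I .
\end{equation}
In generation $0$ we have $s_I=0$ by (E2). For $I=[x,x+1]$ we have $a_x\le s_I+D$.

\emph{Step 2: counting the lines.} We claim that w.h.p., for every $\ell$, every block $J$ and every block length $h$ with $1<h\le|J|$,
\begin{equation}\label{eq:entropy}
\sum_{I\subset J,\ |I|=h}\zeta_I\le A'N+A'M\sum_{I\subset J,\ |I|>h}\log(2+\|g^I\|_1),
\end{equation}
where $A'$ is an absolute constant. The lines on the left are determined by a code, consisting of the initial value and slope of $p_J$ and the profiles on the right. For a fixed code these lines are adapted, so the variables $\zeta_I$ on the left are independent. By the exponential Markov inequality, the probability that some code violates \eqref{eq:entropy} is at most
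\[
C(H^2+1)^2e^{-A'N}\prod_{I\subset J,\ |I|>h}\ \sum_{g:\,|g_0|\le100M}C^M(2+\|g\|_1)^{-A'M}.
\]
By \eqref{eq:count} each sum is at most $1$ for large $A'$. A union bound over $J$ and $h$ proves the claim.

The rest of the proof is deterministic. Let $\bP$ and $\bE$ refer to a uniform point of $[0,H]$. Let $I_j$ be its block of generation $j$, and let $\bE_j$ be the conditional expectation given $I_j$. Put
\[
\delta:=1/K,\qquad Y_j:=y_{I_j}/N^{3/2},\qquad d_j:=Y_{j+1}-Y_j,\qquad\mu_j:=\bE_jd_j .
\]
Then $Y_0=o(1)$ and $Y_j\ge-o(1)$, uniformly. Define $\omega_j\sqrt\delta$ to be $(\bE_jd_j^2)^{1/2}$ if $g^{I_j}$ is small, and $\bE_j|d_j|$ otherwise. In the first case $|d_j|\le1$ for large $H$. By \eqref{eq:y}, $r(g^{I_j})\le\sqrt\lambda\,\omega_j+C$. With sums over $j<K$, let
\[
\Sigma:=1+\Big(\sum\delta\omega_j^2\Big)^{1/2},\qquad\Xi:=\frac1N\sum\zeta_{I_j},\qquad G:=1+\bE\sum|\mu_j| .
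\]
Put $\bar\kappa:=(1+\eps)\kappa$. Divide \eqref{eq:block} by $N^{3/2}$ and use H\"older's inequality. This gives $\eta_j\ge0$ with
\begin{equation}\label{eq:drift}
|\mu_j|\le\bar\kappa\,\delta\sqrt{\omega_j}+\eta_j,\qquad\sum\eta_j\le C_\eps\lambda^{-1/4}\big(\Sigma^{3/4}+\sqrt{\Sigma\Xi}+\Xi\big).
\end{equation}

\emph{Step 3: a bound on $G$.} We first prove a variant of Burkholder's weak type inequality \cite{Burk}:
\begin{equation}\label{eq:weak}
\bP(\Sigma>t)\le CG/t,\qquad t\ge1 .
\end{equation}
Let $\tau$ be the first $j$ with $Y_j>t$ or $\sum_{i\le j}|\mu_i|>t$, and let $\tau=K$ if there is none. Optional stopping and Markov's inequality give $\bP(\tau<K)\le CG/t$. Put $\chi(x):=x^2/(1+|x|)$, so that $e^{-x}-1+x\ge\chi(x)/3$. Summing the increments of $e^{-Y_j/t}$ up to $\tau$ gives
\[
\frac1{3e}\,\bE\sum_{j<\tau}\chi(d_j/t)\le\bE e^{-Y_\tau/t}-\bE e^{-Y_0/t}+\frac{eG}t\le\frac{CG}t .
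\]
For $j<\tau$ we have $\bE_j|d_j|=\mu_j+2\bE_jd_j^-\le5t$. Hence $\delta\omega_j^2\le6t^2\bE_j\chi(d_j/t)$. Indeed, this follows from $|d_j|\le1$ for a small profile, and from the convexity of $\chi$ otherwise. So $\bE\sum_{j<\tau}\delta\omega_j^2\le CGt$, and \eqref{eq:weak} follows. In particular $\bE\Sigma^p\le CG^p$ for $0<p\le3/4$.

By concavity, $\sum\log(2+\|g^{I_j}\|_1)\le K\log(C\sqrt\lambda\,\Sigma)\le CN\Sigma^{1/3}$. Multiply \eqref{eq:entropy} by $h/|J|$ and sum over $h$ to get
\[
\bE_i\sum_{j\ge i}\zeta_{I_j}\le CN\,\bE_i\Sigma^{1/3}.
\]
As in Garsia's lemma \cite{Garsia}, it follows that
\[
\bE\,\Xi^2\le\frac2{N^2}\bE\sum_i\zeta_{I_i}\bE_i\sum_{j\ge i}\zeta_{I_j}\le C\,\bE[\Xi\,\Sigma^{1/3}].
\]
Therefore $\bE\,\Xi^2\le CG^{2/3}$, and $\bE\sqrt{\Sigma\Xi}\le(\bE\Sigma^{2/3})^{3/4}(\bE\,\Xi^2)^{1/4}\le CG^{2/3}$. Now \eqref{eq:drift} yields $G\le C\sqrt G+C_\eps\lambda^{-1/4}G^{3/4}$. For large $M$ we conclude that
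\begin{equation}\label{eq:apriori}
G\le C,\qquad\bE\sum\delta\omega_j^{3/4}\le C,\qquad\bE\sum\eta_j\le C_\eps\lambda^{-1/4}.
\end{equation}

\emph{Step 4: verification.} Let $\Psi_j:=\Phi(1+\eps-j\delta,\,Y_j+\eps)$. At these arguments $\Phi_y\le C_\eps$. Call $j$ \emph{regular} if $\omega_j\le\lambda$ and $Y_j\le\lambda$. Since $r_0\ge\lambda^2$, the profile at a regular index is small, and so $|d_j|\le\lambda\sqrt{M\delta}$. Taylor's formula, \eqref{eq:drift} and \eqref{eq:bellman} give, uniformly over regular indices,
\[
\bE_j\Psi_{j+1}-\Psi_j=-\delta\Phi_t+\mu_j\Phi_y+\tfrac12\delta\omega_j^2\Phi_{yy}+o(\delta)\le C_\eps\eta_j+o(\delta).
\]
At the other indices, monotonicity in $t$ and concavity in $y$ give the bound $C_\eps(\delta\sqrt{\omega_j}+\eta_j)$. By \eqref{eq:apriori} and Markov's inequality, $\bE\sum\delta1(j\text{ is not regular})\le C\lambda^{-3/4}$. By H\"older's inequality these indices contribute at most $C_\eps\lambda^{-1/4}$ in total. Since $a_x/N^{3/2}\le Y_K+\eps$ on $[x,x+1]$,
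\[
\frac1{HN^{3\gamma/2}}\sum_xa_x^\gamma\le\bE\Psi_K\le\Phi(1+\eps,2\eps)+C_\eps\lambda^{-1/4}+o(1).
\]
Let $H\to\infty$, then $M\to\infty$, then $\eps\to0$. \qed

\subsection{Proof of Proposition \ref{prop:flow}(ii)}
Fix a small $\eps>0$, and now define $\Phi$ and $\omega_*$ with $\bar\kappa:=(1-\eps)\kappa$. Choose $\rho\ge2$ with $\kappa\sqrt{\rho-1}>\bar\kappa\sqrt\rho$, and $z_1$ with $q/(z+q)\le\eps$ for $z\ge z_1$. Further constants are chosen in the following order: a small $\theta$, a large power of two $M$, and large integers $s_0$, $s_1$, $m_0$. Choose $K$ so that $m:=\lfloor(1-\eps)H/M^K\rfloor$ lies in $[m_0,m_0M)$, and cut $[0,mM^K]$ into blocks.

\emph{Step 1: the construction.} The blocks of generation $0$ carry the restrictions of the line of slope $s_1$ started from $0$. Suppose a block $I$ carries a line of slope $s$, and let $t:=\log|I|$. We refine as long as $t>\eps N$. Call $I$ \emph{active} if $s\ge s_0$ and $z=s/\vartheta(t)\le z_1$. By Lemma \ref{lem:ode}, $\omega:=\omega_*(t,s)$ is then comparable to $s^{2/3}$, with constants depending on $\eps$. Put
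\[
D:=\lfloor\omega\sqrt\lambda/\rho\rfloor,\qquad\Gamma:=\lceil\bar\kappa\lambda\sqrt\omega\rceil .
\]
For $g\in\mathcal P_\rho$, consider the trajectory with the same initial value as the line, and with slope $s+\Gamma+D(g_{i+1}-g_i)$ on the $i$th child. The block \emph{succeeds} if one of these trajectories ends at or below the line. In that case we choose one and give its pieces to the children. The children of failed or inactive blocks receive the restrictions of the old line.

Success means that $\Gamma+\min_g\nu(g)\le0$ in the recentered flow. As $s\to\infty$ we have $\Gamma/\sqrt D\to\bar\kappa\lambda^{3/4}\sqrt\rho$. By Lemmas \ref{lem:gauss}(ii) and \ref{lem:clt}, and the symmetry of $\W_k$, the failure probability along an adapted line is as small as we wish if $M$ and then $s_0$ are large.

Generation $j$ has $Q=mM^j$ blocks. Their lines are determined by the choices made in earlier generations. By \eqref{eq:count} there are at most $(C\rho)^{2Q}$ possible sets of choices, and for each fixed set the lines are adapted with deterministic slopes. So Lemma \ref{lem:union} applies, with $A$ independent of $M$. With probability at least $1-2e^{-m_0}$, at most a fraction $\theta$ of the blocks fail in every generation. We work on this event.

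\emph{Step 2: few slopes become small.} Let $o(1)$ refer to $s_0,H\to\infty$. In a successful block, the children's slopes $s'$ satisfy $s'/s=1+o(1)$. The average of $s'-s$ is at least $\bar\kappa\lambda\sqrt\omega$, and that of $(s'-s)^2$ is at most $(1+o(1))\lambda\omega^2$. Also $\bar\kappa\sqrt\omega\,s/\omega^2=2z/q^3$ and $\omega^2/s^2=q^4/(z^2t)$. By Taylor's formula, the average of $(s'/s)^{-1/4}$ is at most
\[
1+\frac{\lambda q^4}{tz^2}\Big(\frac5{32}+o(1)-\frac z{2q^3}\Big)\le1+C_\eps\frac\lambda t .
\]
The last inequality holds because $z/(2q^3)\to\frac16>\frac5{32}$ as $z\to0$. The sum of $\lambda/t$ over all generations refined is $\log(1/\eps)+o(1)$. So the average of $s^{-1/4}$ over any generation is at most $C_\eps s_1^{-1/4}$. For large $s_1$, at most a fraction $\theta$ of each generation has $s<s_0$.

\emph{Step 3: verification.} By Lemma \ref{lem:ode}, $\Phi_t$ and $\Phi_{yy}$ change by factors $1+o(1)$ when $t$ and $y$ do, uniformly for $0<z\le2z_1$. So in a successful block, Taylor's formula and \eqref{eq:Phi} show that the average of $\Phi(t-\lambda,s')$ is at least
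\[
\Phi(t,s)+\lambda\Phi_t(t,s)\big(\tfrac43-\tfrac13-1-o(1)\big)\ge(1-2\eps\lambda/t)\,\Phi(t,s).
\]
The last lower bound also holds for a block with $z>z_1$, by the first identity in \eqref{eq:Phi}. The remaining blocks form a fraction at most $2\theta$, and each loses at most $C_\eps N^{3\gamma/2}\lambda/t$. Hence the average of $\Phi$ over the last generation is at least
\[
\big(\eps^{3\eps}\Phi(1,0+)-C_\eps\theta\big)N^{3\gamma/2}.
\]
Choose $\theta$ so that $C_\eps\theta\le\eps$. Write $\eps'$ for quantities that tend to $0$ with $\eps$. Since $\phi(z)\sim z^\gamma$ at infinity, $\Phi(\eps N,s)\le(1+\eps')s^\gamma+\eps'N^{3\gamma/2}$ for all $s$. Let $a_x$ be the final slope at $x$, and let $a_x=0$ beyond $mM^K$. For large $m_0$ and $H$ we have shown that
\begin{equation}\label{eq:lower}
\sum_xa_x^\gamma\ge(c_\gamma-\eps')H(\log H)^{3\gamma/2}.
\end{equation}

\emph{Step 4: extinction.} Each final line ends at or below the start of the next one. By monotonicity, the admissible trajectory $\ell$ with immigration $(a_x)$ is at or below the initial line at $mM^K$. With probability at least $\frac12$, the value of that line there is at most $2s_1H$. The family of one individual survives for $j$ steps of the flow with probability $1/(j+1)$. So with probability at least $2p:=\frac12e^{-2s_1/\eps}$, this population dies out by $H$. Choose $m_0$ so that $2e^{-m_0}\le p$. Then with probability at least $p$, both $\ell_H=0$ and \eqref{eq:lower} hold.

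\emph{Step 5: high probability.} Let $U_H$ be the maximum of $\sum_xa_x^\gamma/(H(\log H)^{3\gamma/2})$ over admissible trajectories with $\ell_H=0$, truncated at $c_\gamma$. Let $c_-:=\liminf\E U_H$. Such trajectories can be concatenated over $j$ consecutive intervals of length $\lfloor H/j\rfloor$, on which the flows are independent. Chebyshev's inequality with $j$ large shows that $U_H\ge c_--o_\P(1)$. Together with Step 4, this gives $c_-\ge c_-+p(c_\gamma-\eps'-c_-)$. Hence $c_-\ge c_\gamma-\eps'$. Letting $\eps\to0$ gives $c_-=c_\gamma$, and so $U_H\to c_\gamma$ in probability. \qed

\subsection{Proof of Theorem \ref{thm:srw}}
Let $d:=\lceil\theta\sqrt n\rceil$. Outside an event of small probability, the walk stays in $(-Ad,Ad)$ up to time $n$, for a large integer $A$. So only finitely many intervals $[id,jd)$ need to be considered.

The levels of any staircase lie in such an interval with $(j-i)d\le R_n+2d$. Precede the walk by an independent passage from $-Ad$ to $0$. The combined path has $O_\P(n)$ steps, and hence at most $O_\P(\sqrt n)$ descents at its most visited level. Apply Lemma \ref{lem:code} and Proposition \ref{prop:flow}(i) from its first visit to $id$.

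Conversely, if $R_n>2d$ there are $i<j$ with $(j-i)d\ge R_n-2d$, such that the walk hits $id$ and then $jd$ by time $n$. Apply Proposition \ref{prop:flow}(ii) from the first visit to $id$. Now let $\theta\to0$. \qed

\section{Increasing subsequences of general random walks}\label{sc4}

\subsection{Brownian embedding}
Let $F$ be the law of $X$. Let $(U_k,V_k)$ be i.i.d.\ pairs, independent of a Brownian motion $B$. Their law has mass $F\{0\}$ at $(0,0)$, and equals $(u+v)F(-du)F(dv)/\E X^+$ on $(0,\infty)^2$. Let $T_0=0$, and let $T_k$ be the first time $t\ge T_{k-1}$ at which $B_t-B_{T_{k-1}}\notin(-U_k,V_k)$. By Skorokhod's theorem \cite{Sk} we may take $S_k=B_{T_k}$, and $T_n/n\to\sigma^2$.

For an integer $h\ge1$, the successive visits of $B$ to different points of $h\Z$ form a rescaled simple symmetric walk. We call its descents \emph{$h$-descents}, and let $V_\gamma^h(t)$ be its functional $V_\gamma$ up to Brownian time $t$. Let $R^B(t)$ be the rise of $B$ on $[0,t]$. By Theorem \ref{thm:srw}, as $t/h^2\to\infty$,
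\begin{equation}\label{eq:BM}
hV^h_\gamma(t)=c_\gamma\big(\log(\sqrt t/h)\big)^{3\gamma/2}\big(R^B(t)+o_\P(\sqrt t)\big).
\end{equation}
Also $R^B(\sigma^2n)=R_n+o_\P(\sqrt n)$. Local time is normalized as an occupation density. So the local times at $xh$ between successive $h$-descents at level $x$ are i.i.d.\ exponential with mean $2h$.

For $x\in\Z$ call $[x,x+1)$ \emph{strip} $x$. Consider subsequences of $S_1,\ldots,S_n$ along which the strip is nondecreasing, and let $m_x$ be the number of terms in strip $x$. Let $Z_\gamma(n)$ be the maximum of $\sum_xm_x^\gamma$. Then $L_n\le Z_1(n)+1$, and in case (b) also $L_n\ge Z_1(n)$. Put $u:=(\log n)^{3/4}$.

\begin{proposition}\label{prop:Z}
Under the assumptions of Theorem \ref{thm:main}(a) or (b),
\[
Z_\gamma(n)=(2/\sigma^2)^\gamma c_\gamma(\tfrac12\log n)^{3\gamma/2}(R_n+o_\P(\sqrt n)).
\]
\end{proposition}

\begin{proposition}\label{prop:L}
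If $X$ has a density, then $L_n=2Z_{1/2}(n)+o_\P(u\sqrt n)$.
\end{proposition}

We need two lemmas. Write $\P_y$ when the walk and $B$ start at $y$. Let $\cL(m)$ be the local time of $B$ at $0$ until the $m$th visit of $S_1,S_2,\ldots$ to strip $0$. Let $P(y,\cdot)$ be the law of the position at the first such visit.

\begin{lemma}\label{lem:ergodic}
In cases (a) and (b), assuming only finite variance, $\E_y\cL(1)\le C$ and $\E_y|\cL(m)/m-\sigma^2|\to0$, uniformly over $y\in[-1,2)$. In case (b), $y$ is restricted to integers. In case (a), moreover,
\begin{equation}\label{eq:mix}
\sup_{y\in[0,1]}\ \sup_{A\subset[0,1),\,|A|\le\delta}\ \sum_{i\ge1}\big|P^i(y,A)-|A|\big|\longrightarrow0\quad\text{as }\delta\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By Tanaka's formula, the mean local time at $0$ during a step from $y$ is $\psi(y):=\E|y+X|-|y|$. This function is monotone on each half-line and has integral $\sigma^2$. For integer $X$, its sum over $\Z$ is also $\sigma^2$. In case (b) the walk is irreducible and recurrent, and an excursion from $0$ visits each site once on average. So $\E_0\cL(1)=\sigma^2$. The excursion visits each of $\pm1$ with positive probability, so $\E_{\pm1}\cL(1)<\infty$. The law of large numbers finishes this case.

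In case (a), let $G_K(y,J):=\sum_{k\ge1}\P_y(S_k\in J,\ S_1,\ldots,S_{k-1}\notin K)$, and define $\widehat G_K$ in the same way for the increments $-X$. Time reversal gives
\[
\int_{J'}G_K(y,J)\,dy=\int_J\widehat G_K(y,J')\,dy .
\]
For $K=J'=[0,1)$ the right side is $|J|$, by recurrence. So the uniform law on $[0,1)$ is invariant for $P$, and under this initial law $\cL(1)$ has mean $\sigma^2$.

Now let $K=[\frac13,\frac23)$, let $J$ be a unit interval, and let $J^*$ be its $\frac13$-neighborhood. Translation gives $G_{[0,1)}(y,J)\le G_K(y',J^*)$ for $|y'-y|\le\frac13$. Average over $y'$ and reverse time. For $y\in[-1,2)$ this gives $G_{[0,1)}(y,J)\le3\sup_w\widehat G_K(w,[-2,3])$. The supremum is finite, because from $[-2,3]$ the walk enters $K$ in a bounded number of steps with probability bounded below. Integrating $\psi$ gives $\E_y\cL(1)\le C$.

The laws $P(y,\cdot)$ have densities, which depend continuously on $y$ in $L^1$. Hence $P$ is a compact operator on $C[0,1]$, and $\sup_{y\in[0,1]}P(y,A)\to0$ as $|A|\to0$. Suppose $Pf=\varrho f$ with $|\varrho|=1$. Invariance and continuity give $\int|f(w)-\varrho f(y)|^2P(y,dw)=0$ for every $y$. The laws $P(y,\cdot)$ at nearby points overlap, so $f$ is locally constant, and hence constant. As $P$ is a compact contraction, it has a spectral gap. Thus $P^i(y,\cdot)$ converges to the uniform law in total variation, exponentially fast and uniformly in $y$. This proves \eqref{eq:mix}. The ergodic theorem gives $\cL(m)/m\to\sigma^2$ in $L^1$ under the uniform initial law. The bound on $\E_y\cL(1)$ and the convergence of $P^i$ extend this uniformly to $y\in[-1,2)$.
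\end{proof}

The next lemma shows that a time chosen by looking at $B$ alone is unlikely to fall inside a long step. For a time $\tau$, let $\tau^+$ be the first later time at which $|B-B_\tau|=h$. Call $\tau$ \emph{spoiled} if no $T_k$ lies in $(\tau,\tau^+]$.

\begin{lemma}\label{lem:spoil}
Assume $\E|X|^{2+\eps_0}<\infty$. There are events $E_n$ with $\P(E_n)\to1$, such that for every $B$-measurable time $\tau$,
\[
\P(\tau\text{ is spoiled},\ \tau<T_n,\ E_n\mid B)\le Ch^{-\eps_0}\log n .
\]
\end{lemma}

\begin{proof}
Let $E_n$ be the event that for all $j\le n$ and all powers of two $1\le\rho\le r$,
\[
\#\Big\{k\le j:\ S_k-\min_{[k,j]}S\le\rho,\ \max_{[k,j]}S-S_k\le r\Big\}\le A\rho r\log n,
\]
and that the same holds for $-S$. Only $r\le n$ matters. Run the walk backwards from $j$. At each counted time it is within $\rho$ of its running minimum, which has dropped by at most $2r$. From such a time, the running minimum drops by a further $\rho$ within $C\rho^2$ steps with probability at least $\frac12$. A violation therefore requires $cA(r/\rho)\log n$ disjoint trials with at most $2r/\rho$ successes. For large $A$ this has probability at most $n^{-2}$, so $\P(E_n)\to1$.

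Condition on $B$. If $T_k\le\tau$, put $b_k^-:=S_k-\min B$ and $b_k^+:=\max B-S_k$, with extrema over $[T_k,\tau^+]$. Then $b_k^-+b_k^+\ge h$. Step $k+1$ outlasts $\tau^+$ only if $U_{k+1}\ge b_k^-$ and $V_{k+1}\ge b_k^+$. Given the earlier pairs, this has probability
\[
\pi_k\le C(1+b_k^-)^{-1-\eps_0}(1+b_k^+)^{-1-\eps_0}.
\]
Group the indices by the dyadic sizes of $1+b_k^\pm$. On $E_n\cap\{\tau<T_n\}$,
\[
\sum_{k:\,T_k\le\tau}\pi_k\le C\log n\sum_{r\ge h/2}\sum_{\rho\le r}(\rho r)^{-\eps_0}\le Ch^{-\eps_0}\log n .
\]
Stop the sequence just before its partial sums exceed this bound, and apply a union bound.
\end{proof}

Both propositions are proved with \emph{tasks}. A task consists of waiting until some specified event has occurred, and is then declared failed or not. A \emph{list} is a sequence of tasks, carried out in succession from time $0$. A task that starts earlier will never end later. So a list is completed by a given time whenever its events can be found, in the right order, before that time. We apply Lemma \ref{lem:union} to deterministic families of lists, which allows us afterwards to choose a list depending on the whole path.

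Below, $K$ is a large constant and $\theta$ is a small one. We let $n\to\infty$, then $\theta\to0$, then $K\to\infty$. We restrict to the event that $|B|\le K\sqrt n$ on $[0,T_n]$, and that $hV_1^h(T_n)\le Ku^2\sqrt n$ for the value of $h$ in use. By \eqref{eq:BM}, its probability is close to one.

\subsection{Proofs of Propositions \ref{prop:Z} and \ref{prop:general}}
Let $m:=\lceil\theta u^2\rceil$.

\emph{Upper bound.} Take $h=1$. A task at level $x$ waits for $m$ visits of the walk to strip $x$. It fails if $B$ meanwhile makes fewer than $c_0m$ descents at level $x$, where $c_0:=(1-\theta)\sigma^2/2$. By Lemma \ref{lem:ergodic}, its conditional failure probability tends to $0$ uniformly. For fixed $A$, there are $e^{O(\sqrt n)}$ lists of at most $A\sqrt n$ tasks with nondecreasing levels in the relevant range. W.h.p.\ none has more than $\sqrt n$ failures. If $A$ is large, no list of $\lfloor A\sqrt n\rfloor$ tasks is then completed by time $n$, because it would produce a staircase longer than $Ku^2\sqrt n$.

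Given a subsequence with counts $m_x$, consider the list with $\lfloor m_x/m\rfloor$ tasks at level $x$. It is completed by time $n$, so it belongs to our family. If $f_x$ of its tasks at level $x$ fail, it produces a staircase whose counts satisfy $m_x\le a_x/c_0+m(f_x+1)$. Hence
\[
Z_\gamma(n)\le c_0^{-\gamma}V^1_\gamma(T_n)+C_K\theta^\gamma u^{2\gamma}\sqrt n ,
\]
and \eqref{eq:BM} gives the upper bound.

For an arbitrary law with finite variance, choose $k_0$ so that $B$ hits $1$ and then $-1$ before $T_{k_0}$ with probability at least $\frac12$. Each visit to strip $x$ is then followed within $k_0$ steps by a descent at level $x$, with conditional probability at least $\frac12$. Using every $k_0$th visit, the argument applies with $c_0=1/(3k_0)$. So $Z_1(n)=O_\P(u^2\sqrt n)$, which proves Proposition \ref{prop:general}.

\emph{Lower bound.} Take $h:=\lceil(\log n)^{2/\eps_0}\rceil$ and $Q:=\sqrt n/h$. A task is now specified by a level $x$ and a band of $b$ consecutive strips in $[xh,(x+1)h)$. It waits for $m$ $h$-descents at level $x$. Let $\tau$ be the first time during the task at which $B=xh$, and let $\tau^*$ be its end. The task \emph{succeeds} if during it the walk makes
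\[
\mu:=\lceil(1-\theta)2mh/(b\sigma^2)\rceil
\]
visits to the lowest strip of the band, then $\mu$ visits to the next strip, and so on through the band. It \emph{fails} if it does not succeed and $\tau$ is not spoiled.

We claim that the conditional failure probability tends to $0$ uniformly. Let $T$ be the first $T_k>\tau$, and suppose $T\le\tau^+$, so that $|B_T-xh|\le h$. From time $T$ follow a moving target strip $f$. Starting from the strip of $B_T$, the target moves by one strip towards the bottom of the band each time the walk visits it. It then climbs the band, waiting for $\mu$ visits in each strip, and afterwards stays put. Thus $|f-xh|\le h$, and $f$ has total variation at most $3h$. Let $\cL^f$ be the local time accumulated by $B$ at the current level $f$. By Lemma \ref{lem:ergodic}, the amount of $\cL^f$ needed to finish the band is
\[
b\mu\sigma^2+O_\P(h)+o_\P(b\mu)=(1-\theta+o_\P(1))\,2mh .
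\]
On $[T,\tau^*]$ the local time at $xh$ is $(1+o_\P(1))2mh$. By Tanaka's formula, it differs from the increment of $\cL^f$ by
\[
O(h)+\int_T^{\tau^*}\big(\operatorname{sgn}(B-f)-\operatorname{sgn}(B-xh)\big)\,dB .
\]
The integrand vanishes when $|B-xh|>h$, so the integral has variance at most $Cmh^2$. Thus $\cL^f$ gains $(1+o_\P(1))2mh$ by time $\tau^*$, which proves the claim.

Let $t:=(1-\theta)\sigma^2n$, so that $t<T_n$ w.h.p. Let $(a_x)$ be the counts of a staircase attaining $V_\gamma^h(t)$, chosen as a function of $B$. Put $k_x:=\lfloor a_x/m\rfloor$. If $\gamma=\frac12$, replace $k_x$ by $0$ when it exceeds $\theta^{-2}$; at such a level $\sqrt{a_x}\le\sqrt\theta\,a_x/u$. Since $\sum_xa_x\le Ku^2Q$,
\[
\sum_xk_x\le KQ/\theta,\qquad\sum_x(mk_x)^\gamma\ge V_\gamma^h(t)-C_K\sqrt\theta\,u^{2\gamma}Q .
\]
Form a list with $k_x$ tasks at level $x$. If $\gamma=1$, each of their bands is the single strip $xh$. If $\gamma=\frac12$, their bands are consecutive, start at $xh$, and have $\lfloor h/k_x\rfloor$ strips each. The list is completed by time $t$. There are $e^{O(Q)}$ possible lists, so w.h.p.\ it has at most $Q$ failures. Its times $\tau$ are functions of $B$, so by Lemma \ref{lem:spoil} w.h.p.\ at most $Q$ of them are spoiled.

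If all tasks at level $x$ succeed, they contribute at least $(1-o(1))h((1-\theta)2mk_x/\sigma^2)^\gamma$ to $Z_\gamma(n)$. Each unsuccessful task reduces this by at most $Chm^\gamma$. Therefore
\[
Z_\gamma(n)\ge(1-2\theta)(2/\sigma^2)^\gamma\,hV_\gamma^h(t)-C_K\sqrt\theta\,u^{2\gamma}\sqrt n .
\]
As $\log h=o(\log n)$, formula \eqref{eq:BM} gives the lower bound. \qed

\subsection{Proof of Proposition \ref{prop:L}}
Cut each strip into $J$ equal \emph{cells}. Among the first $\lfloor tJ\rfloor$ visits to a strip, let $L(J,t)$ be the length of the longest increasing subsequence inside a given cell. We claim that
\begin{equation}\label{eq:ulam}
\lim_{t\to\infty}\limsup_{J\to\infty}\ \sup\ \P_y\big(|L(J,t)/\sqrt t-2|>\theta\big)=0\qquad\text{for every }\theta>0,
\end{equation}
where the supremum is over starting points and cells. Discard the first visit to the strip. For each later visit $i$ that falls in the cell, record $i/J$ and the relative position in the cell. Compute the factorial moments of this point process on rectangles by the Markov property, summing first over the latest index. By \eqref{eq:mix}, they differ by $o(1)$ from those for i.i.d.\ uniform positions. So the process converges to a Poisson process of unit intensity on $[0,t]\times[0,1]$. The longest increasing subsequence of that process has length $(2+o_\P(1))\sqrt t$ \cite{Ham,LS,VK}, which proves \eqref{eq:ulam}.

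Restrict further to the event $Z_1(n)\le Ku^2\sqrt n$. Let $\rho$ be a large constant, chosen after $\theta$. Changing $u$ by a factor $1+o(1)$, we may assume that $J:=u/\rho$ is an integer. Put $Q:=J\sqrt n$. There are at most $C_KQ$ relevant cells.

\emph{Lower bound.} Let $(m_x)$ attain $Z_{1/2}(n)$. Put $k_x:=\lfloor\sqrt{m_x}/(\theta u)\rfloor$ if $\sqrt{m_x}\le u/\theta$, and $k_x:=0$ otherwise. By the bound on $Z_1(n)$,
\[
\theta u\sum_xk_x\ge Z_{1/2}(n)-C_K\theta u\sqrt n .
\]
For each strip with $k_x\ge1$, take one task for each of its cells, in increasing order. The task waits for $\lfloor J(k_x\theta\rho)^2\rfloor$ visits to the strip. It fails unless they include an increasing subsequence of length at least $2(1-\theta)k_x\theta\rho$ in the cell. This list is completed by time $n$. There are at most $e^{AQ}$ such lists, with $A$ independent of $\rho$. For large $\rho$, \eqref{eq:ulam} and Lemma \ref{lem:union} show that w.h.p.\ there are at most $\theta^2Q$ failures. Each costs at most $2\rho/\theta$. Hence $L_n\ge2(1-\theta)Z_{1/2}(n)-C_K\theta u\sqrt n$.

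\emph{Upper bound.} By Cauchy--Schwarz, $2Z_{1/2}(n)\le(K'-1)u\sqrt n$ for some $K'$ depending on $K$. Take an increasing subsequence of $S_1,\ldots,S_n$ of length $L':=\min(L_n-1,\lceil K'u\sqrt n\rceil)$. Put $r_*:=\lceil\theta\rho\rceil$ and $b:=\lceil\theta^{-2}\rceil$. Split its part in each cell into \emph{long} pieces of length $br_*$, at most one \emph{short} piece whose length is a smaller multiple of $r_*$, and a remainder of length less than $r_*$.

A piece of length $r$ gives a task, which waits for an increasing subsequence of length $r$ in that cell. The task fails if it uses at most $(1-\theta)Jr^2/4$ visits to the strip. The resulting list is completed by time $n$. There are at most $e^{AQ}$ such lists, each with at most $AQ$ tasks, and $A$ is independent of $\rho$. So for large $\rho$ there are w.h.p.\ at most $\theta^2Q$ failures.

Remainders and failed pieces have total length at most $C_K\theta u\sqrt n$. The other tasks use at most $Z_1(n)$ visits in all. So the successful long pieces have total length at most $8Z_1(n)/(Jbr_*)\le8K\theta u\sqrt n$. Let $r_1,\ldots,r_J\ge0$ be the lengths of the successful short pieces in strip $x$. Their tasks use
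\[
m_x\ge\frac{1-\theta}4J\sum_ir_i^2\ge\frac{1-\theta}4\Big(\sum_ir_i\Big)^2
\]
visits to that strip, and $\sum_x\sqrt{m_x}\le Z_{1/2}(n)$. Altogether
\[
L'\le2(1-\theta)^{-1/2}Z_{1/2}(n)+C_K\theta u\sqrt n .
\]
For small $\theta$ the right side is less than $K'u\sqrt n$, so $L'=L_n-1$. \qed

\subsection{Proofs of Theorem \ref{thm:main} and its corollaries}
By Donsker's theorem and L\'evy's identity, $R_n/(\sigma\sqrt n)$ converges in distribution to $B^*>0$. So errors $o_\P(\sqrt n)$ are negligible compared with $R_n$. Since
\[
(2/\sigma^2)^\gamma c_\gamma2^{-3\gamma/2}=\big(2^{-3/2}\beta^2\Lambda_\gamma/\sigma^2\big)^\gamma,
\]
Proposition \ref{prop:Z} with $\gamma=1$ gives part (b) of Theorem \ref{thm:main}. With $\gamma=\frac12$ and Proposition \ref{prop:L}, it gives part (a).

The convergence in distribution in Corollary \ref{cor:law} follows. As observed in \cite{ABP}, restarting the walk each time an increasing subsequence of length $r$ is completed gives $\P(L_n\ge jr)\le\P(L_n\ge r)^j$. Together with tightness, this gives uniform exponential tails for the normalized lengths, and hence convergence of moments.

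For Corollary \ref{cor:feller}, apply Theorem \ref{thm:main} to the time intervals $[sn,tn]$, with $s<t$ in a finite grid. The length of the longest increasing subsequence is monotone in the interval, and the rescaled rise is asymptotically equicontinuous in $s$ and $t$. So the approximation of the length by a multiple of the rise holds uniformly over subintervals of $[0,n]$, with an error $o_\P(\sqrt n)$ in the rise. Take the interval from the last time of the minimum to $n$. The rise on it is the maximal height of this fragment above its starting point. Divided by $\sqrt n$, it has a strictly positive limit in distribution. By Feller's identity \cite[XII.8]{Feller}, \cite[Lemma 2.1]{PT}, the fragment shifted to start at $0$ has the law of $(S^\uparrow_k,\,0\le k\le N_n^+)$. \qed

\begin{thebibliography}{99}
\bibitem{AHS} E. A\"id\'ekon, Y. Hu and Z. Shi. An infinite-dimensional representation of the Ray--Knight theorems. \emph{Sci. China Math.} 67, 2024.
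\bibitem{ABP} O. Angel, R. Balka and Y. Peres. Increasing subsequences of random walks. \emph{Math. Proc. Cambridge Philos. Soc.} 163, 2017.
\bibitem{BLG} J. Bertoin and J.-F. Le Gall. The Bolthausen--Sznitman coalescent and the genealogy of continuous-state branching processes. \emph{Probab. Theory Related Fields} 117, 2000.
\bibitem{Burk} D. L. Burkholder. Martingale transforms. \emph{Ann. Math. Statist.} 37, 1966.
\bibitem{COP} X. Cheng, F. Otto and M. Palmieri. Asymptotics of a planar isoperimetric problem with a white-noise volume term. arXiv:2609.08726.
\bibitem{COPW} X. Cheng, F. Otto, M. Palmieri and A. Wachtel. A geometrically linear approximation of min-max optimal matching. arXiv:2609.08680.
\bibitem{DW} J. Ding and M. Wirth. Correlation length of the two-dimensional random field Ising model via greedy lattice animal. \emph{Duke Math. J.} 172, 2023.
\bibitem{Feller} W. Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed. Wiley, 1971.
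\bibitem{GGN} S. Ganguly, V. Ginsburg and K. Nam. Last passage percolation in hierarchical environments. Preprint, 2024.
\bibitem{Garsia} A. M. Garsia. \emph{Martingale Inequalities}. Benjamin, 1973.
\bibitem{Ham} J. M. Hammersley. A few seedlings of research. \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, Vol. I, 1972.
\bibitem{Knight} F. B. Knight. Random walks and a sojourn density process of Brownian motion. \emph{Trans. Amer. Math. Soc.} 109, 1963.
\bibitem{LSh} T. Leighton and P. Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \emph{Combinatorica} 9, 1989.
\bibitem{LS} B. F. Logan and L. A. Shepp. A variational problem for random Young tableaux. \emph{Adv. Math.} 26, 1977.
\bibitem{Men} J. R. G. Mendon\c ca. Empirical scaling of the length of the longest increasing subsequences of random walks. \emph{J. Phys. A} 50, 2017.
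\bibitem{MSH} J. R. G. Mendon\c ca, H. Schawe and A. K. Hartmann. Asymptotic behavior of the length of the longest increasing subsequences of random walks. \emph{Phys. Rev. E} 101:032102, 2020.
\bibitem{OPW} F. Otto, M. Palmieri and C. Wagner. On minimizing curves in a Brownian potential. arXiv:2503.12471.
\bibitem{PP} R. Pemantle and Y. Peres. Non-universality for longest increasing subsequence of a random walk. \emph{ALEA} 14, 2017.
\bibitem{PT} J. Pitman and W. Tang. Extreme order statistics of random walks. arXiv:2007.13991.
\bibitem{SM} G. Schehr and S. N. Majumdar. Universal order statistics of random walks. \emph{Phys. Rev. Lett.} 108, 2012.
\bibitem{Sk} A. V. Skorokhod. \emph{Studies in the Theory of Random Processes}. Addison-Wesley, 1965.
\bibitem{VK} A. M. Vershik and S. V. Kerov. Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux. \emph{Soviet Math. Dokl.} 18, 1977.
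\bibitem{Wendel} J. G. Wendel. Order statistics of partial sums. \emph{Ann. Math. Statist.} 31, 1960.
\end{thebibliography}
\end{document}
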